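# The exact single-pass threshold for submodular maximization over a matroid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be the positive root of $e^\alpha=\alpha+2$, and let $\rho=1/(\alpha+2)=0.3178\ldots$. Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen gave a single-pass $(\rho-\varepsilon)$-approximation for maximizing a monotone submodular function over a matroid of rank $k$, storing $O(k)$ elements. Hajiaghayi, Mittal and Monemizadeh ruled out the ratio $0.31857$ for memory $k\,\mathrm{polylog}\,n$ and conjectured that $\rho$ is optimal. We prove the conjecture with a much stronger memory bound: achieving $\rho+\varepsilon$ requires memory $2^{k^{\Omega_\varepsilon(1)}}$. This holds for unweighted coverage over a partition matroid. It also shows that $\rho$ is the optimal randomized competitive ratio for online submodular maximization with free disposal over partition matroids.

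## 1. Introduction

The $n$ elements of a matroid of rank $k$ arrive in adversarial order. After one pass, an algorithm must output an independent set that approximately maximizes a nonnegative monotone submodular function.

### Previous results

For a cardinality constraint, the optimal ratio is $1/2$ [2, 8]. For matroids, the following was known.

- **Algorithms.** Chakrabarti and Kale [4] achieved $1/4$. Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen [7, Section 3] achieved $\rho-\varepsilon$ for every fixed $\varepsilon>0$, with $O(k)$ stored elements and $\widetilde O(k)$ additional memory. With memory exponential in $k$ and independent of $n$, the ratio $1/2-\varepsilon$ is achievable [10].
- **Hardness for near-linear memory.** Hajiaghayi, Mittal and Monemizadeh [9] ruled out $0.31857$ for algorithms with $k\,\mathrm{polylog}\,n$ bits. Their construction is numerically optimized and verified by interval arithmetic. They conjectured that $\rho$ is tight.
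- **Hardness for larger memory.** The instances of [9] have $n=k^{1+o(1)}$ arrivals, so an algorithm that stores $k^2$ elements can keep them all. For memory an arbitrary polynomial in $k$, the best hardness threshold I know of is $1/2$ [8, 10].
- **Online algorithms with free disposal.** In this model the algorithm holds an independent set at all times and cannot recover discarded elements. Chan, Huang, Jiang, Kang and Tang [5] gave a randomized $(\rho-\varepsilon)$-competitive algorithm for partition matroids. They also improved the hardness threshold $1/2$ of [3] to $0.382$ for deterministic algorithms, and further for a restricted class of deterministic algorithms.

### Model and results

As in [9], the algorithm knows a *catalogue* in advance. This is a finite set $V$ split into parts, together with a coverage function $f$ on $V$. Each element covers a set of *features*, and $f(A)$ is the measure of the features covered by $A$. A set is independent if it has at most one element in each part.

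An input is a sequence of distinct elements of $V$, and $\mathrm{OPT}$ is the largest value of an independent set of input elements. Computation and random bits are free. "Memory $S$" may mean either of the following.

- **Element model.** The algorithm keeps a buffer of at most $S$ elements between arrivals, together with unlimited other information. An element that is rejected or evicted is lost. The output is an independent subset of the final buffer.
- **Bit model.** The algorithm keeps an arbitrary $S$-bit state between arrivals. It outputs an independent set $A\subseteq V$ and receives the value of those elements of $A$ that occurred in the input.

Since the whole catalogue is known, lower bounds in these models also apply to algorithms that use value and independence oracles.

**Theorem 1.** For every $\varepsilon\in(0,1)$ there are $c,C,k_0>0$ with the following property. For all integers $k\ge k_0$ and $1\le S\le 2^{k^c}$, there are a catalogue and a distribution on inputs such that every single-pass algorithm with memory $S$, in either model, satisfies
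$$\Pr\big[\text{value of the output}>(\rho+\varepsilon)\,\mathrm{OPT}\big]\le\varepsilon .$$
The catalogue has $k$ parts and $|V|\le CkS^C$ elements. The objective is an unweighted coverage function on at most $Ck\log|V|$ features. All inputs have rank $k$ and the same length.

The value of the output never exceeds $\mathrm{OPT}$, so on some fixed input the expected ratio is at most $\rho+2\varepsilon$. Combining Theorem 1 with the algorithms of [7] and [5] gives two tight results.

**Corollary 2.**

1. With memory $k\,\mathrm{polylog}\,n$, the supremum of the achievable single-pass ratios is exactly $\rho$. The same holds with memory $\mathrm{poly}(k,\log n)$, and even with memory $2^{k^{o(1)}}n^{o(1)}$.
2. The supremum of the randomized competitive ratios for online monotone submodular maximization with free disposal over partition matroids is exactly $\rho$.

For the first part take $S=\lfloor 2^{k^c}\rfloor$. For the second take $S=k$ in the element model. When $S$ is polynomial in $k$, the hard instances have polynomial size. By the algorithm of [10], some upper limit on $S$ in terms of $k$ is necessary in Theorem 1.

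### Ideas and credit

The skeleton comes from Chen and Peng's lower bound for *dynamic* submodular maximization [6], which extends a path construction of [8]. They define a coverage objective by running a random stopping process independently down the branches of a tree, and they hide the valuable path. They then prove a *large-gap* property and an *indistinguishability* property. We follow the same plan.

To exploit the matroid, each part follows a random walk, and its valuable element arrives when the walk first attains its maximum. Random delays synchronize the walks. Both devices are due to Assadi, Jiang and Xiang [1], who used them for matching. The paper [9] applies such walks to coverage. We share its language of buyers and offers, its linear charging argument, and the principle that a wrong guess forces two walks to have the same future.

Two ingredients are new.

1. **An exact offer rule** (Section 2). A triangular linear system defines offer probabilities that make the charging inequality hold on every path of the walk, with no loss. This gives the constant $\rho$.
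2. **A deletion map on strings** (Section 3). It realizes the required coupling of walks with exponentially many possible hidden keys. This gives the memory bound.

Here is the accounting behind the proof. For $q\in[0,1]$, put
$$\psi(q)=1-q+q\ln q=\int_q^1(-\ln x)\,dx,\qquad \psi(0)=1 .$$
Maximizing $1-e^{-x}-qx$ over $x$ shows that
$$1-e^{-x}\le\psi(q)+qx\qquad(x\ge0). \tag{1}$$
The elements that the algorithm manages to keep will cover each feature almost independently. We give each feature a multiplier $q$ and apply (1). The feature pays $\psi(q)$, and the linear term is charged to the parts. We arrange for the total payment to be about $\rho$, while the hidden solution covers almost every feature.

## 2. The offer process

Write $K=e^\alpha=\alpha+2=1/\rho$. Fix an integer $m\ge1$, and put $\lambda=1+1/m$ and $Q=2m+1$. Call $m$ of the symbols of $\mathbb Z_Q$ *up* and the other $m+1$ *down*. For a sequence $z$ of symbols, define
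$$M_t(z)=\lambda^{\#\{i\le t:\ z_i\text{ up}\}-\#\{i\le t:\ z_i\text{ down}\}} .$$
For independent uniform symbols, $M_t$ is a martingale that tends to $0$ almost surely. By the gambler's ruin formula, $Z=\sup_{t\ge0}M_t$ satisfies
$$\Pr[Z\ge\lambda^i]=\lambda^{-i}\qquad(i=0,1,2,\dots). \tag{2}$$

### 2.1 The rule

A *buyer* with horizon $L\in\mathbb N\cup\{\infty\}$ observes independent uniform symbols $z_t$ and independent uniform coins $y_t\in[0,1)$, at times $1\le t\le L$. Its *price* is $P_t=\rho M_t(z)$. Write
$$P[t,t']=\sup_{t\le i\le t'}P_i,\qquad p_n=\rho\lambda^{-n},\qquad b_n=Kp_n=\lambda^{-n}.$$

The buyer makes *offers* at times $0=t_0<t_1<\cdots$, with $P_{t_n}=p_n$. Suppose that offer $n$ has been made. Let $v_1<v_2<\cdots$ be the later times, up to $L$, at which the price equals $p_{n+1}$. Define $\pi_1,\pi_2,\dots$ recursively by
$$\sum_{l\le i}\pi_l\,\big(b_n-P[v_l,v_i]\big)^+=\big(b_n-P[t_n,v_i]\big)^+ . \tag{3}$$
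The coefficient of $\pi_i$ is $b_n-p_{n+1}>0$. So $\pi_i$ is well defined, and it is known at time $v_i$.

**Lemma 3.** For every $i$, we have $\pi_i\ge0$ and $\sum_{l\le i}\pi_l\le1$. If $P[t_n,v_i]\ge b_n$, then $\pi_i=0$.

*Proof.* Write (3) as $\sum_{l\le i}\pi_l\beta_{l,i}=\gamma_i$, and note that $\beta_{l,i}\ge\gamma_i\ge0$. We use induction on $i$. Clearly $\pi_1\ge0$. For $l<i$,
$$\beta_{l,i}=\min(\beta_{l,i-1},\beta_{i-1,i}),\qquad \gamma_i=\min(\gamma_{i-1},\beta_{i-1,i}).$$
By the induction hypothesis, $\sum_{l<i}\pi_l\beta_{l,i}$ is therefore at most $\gamma_{i-1}$ and at most $\beta_{i-1,i}$. Hence it is at most $\gamma_i$, and $\pi_i\ge0$.

If $\gamma_i=0$, then $\pi_i=0$ and the bound on the sum is inherited. If $\gamma_i>0$, the bound follows from $\gamma_i\sum_{l\le i}\pi_l\le\sum_{l\le i}\pi_l\beta_{l,i}=\gamma_i$. ∎

The buyer makes offer $n+1$ at the first $v_i$ for which $y_{v_i}\cdot(1-\sum_{l<i}\pi_l)<\pi_i$. If there is no such $v_i$, it makes no further offer. Thus
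$$\Pr[t_{n+1}=v_i\mid z,\ y_{\le t_n}]=\pi_i .$$
Whether the buyer makes an offer at time $t$ depends only on $z_{\le t}$ and $y_{\le t}$.

Let $\nu$ be the index of the last offer, and let $\tau=t_\nu$. The proof of Lemma 5 shows that $\nu$ is almost surely finite when $L=\infty$. The buyer's *multiplier* is
$$q=\begin{cases}\min\{1,\ \max(b_\nu,\,P[\tau,L])\}&\text{if }L=\infty\text{ or }P_L\le p_{\nu+1},\\[2pt] 0&\text{otherwise.}\end{cases}$$

### 2.2 The pathwise inequality

**Lemma 4.** Let $L$ be finite. Fix the entire sequence $z$, and fix coins $y_{\le t}$ for which the buyer makes an offer at time $t$. Then
$$\mathbb E_{y_{>t}}[q]\le P[t,L].$$

*Proof.* We use backward induction on $t$. Let $t=t_n$.

If $P_L>p_{n+1}$, then $q=0$, because $\nu\ge n$. This includes the base case $t=L$.

If $P[t,L]\ge b_n$, then $q\le\max(b_\nu,P[\tau,L])\le P[t,L]$ for all values of the coins.

Now suppose that $P_L\le p_{n+1}$ and $P[t,L]<b_n$. The price visits $p_{n+1}$ after time $t$, and it stays at or below $p_{n+1}$ after its last visit. So equation (3) for the last visit reads
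$$\sum_l\pi_l\,\big(b_n-P[v_l,L]\big)=b_n-P[t,L].$$
If no further offer is made, then $q=b_n$. If the next offer is made at $v_l$, the induction hypothesis applies. Therefore
$$\mathbb E[q]\le\sum_l\pi_lP[v_l,L]+\Big(1-\sum_l\pi_l\Big)b_n=P[t,L].\qquad∎$$

### 2.3 The value of the process

**Lemma 5.** For every $\delta>0$, there are $m$ and a finite $L\ge 1$ such that $\mathbb E[\psi(q)+P_\tau]\le\rho+\delta$.

*Proof.* First let $L=\infty$.

*The number of offers.* Condition on the history up to offer $n$. Almost surely, the price then visits $p_{n+1}$ a finite positive number of times, and it stays below that level afterwards. Equation (3) for the last visit gives
$$\sum_l\pi_l\,\big(b_n-P[v_l,\infty]\big)^+=\big(b_n-P[t_n,\infty]\big)^+ .$$
Each $v_l$ is a stopping time at which $\pi_l$ is known. Given the history up to $v_l$, the variable $P[v_l,\infty]$ is distributed as $p_{n+1}Z$. Likewise, $P[t_n,\infty]$ is distributed as $p_nZ$. Taking expectations shows that the conditional probability of another offer is
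$$\mathbb E\Big[\sum_l\pi_l\Big]=\theta:=\frac{\mathbb E(K-Z)^+}{\mathbb E(K-Z/\lambda)^+}\in(0,1).$$
Hence $\Pr[\nu\ge n]=\theta^n$. Define $\alpha_m>0$ by $\theta=\lambda^{-\alpha_m}$. Then
$$\mathbb E P_\tau=\rho\sum_{n\ge0}(1-\theta)\theta^n\lambda^{-n}=\rho\,\frac{1-\lambda^{-\alpha_m}}{1-\lambda^{-\alpha_m-1}} . \tag{4}$$

*The multiplier.* Suppose that $q<b_n$. Then $\nu\ge n+1$ and $P[\tau,\infty]<b_n$. The last assertion of Lemma 3 gives $P[t_i,t_{i+1}]<b_i$ for every $i<\nu$. Together these imply
$$P[t_{n+1},\infty]<b_n=\lambda K p_{n+1}.$$
With $r_m=\Pr[Z<\lambda K]$, it follows that $\Pr[q<b_n]\le r_m\theta^{n+1}=r_m\,b_{n+1}^{\alpha_m}$. Every $x\in(0,1]$ lies in some interval $(b_{n+1},b_n]$, so $\Pr[q<x]\le r_mx^{\alpha_m}$. Consequently,
$$\mathbb E\psi(q)=\int_0^1(-\ln x)\Pr[q<x]\,dx\le\frac{r_m}{(1+\alpha_m)^2}. \tag{5}$$

*The limit $m\to\infty$.* By (2), $\mathbb E[Z;\,Z<x]=(1-1/\lambda)\lceil\log_\lambda x\rceil$ for $x>1$. This tends to $\alpha$ both for $x=K$ and for $x=\lambda K$. Also, $\Pr[Z<K]$ and $r_m$ both tend to $1-1/K=\rho(1+\alpha)$. Therefore
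$$\mathbb E(K-Z)^+\longrightarrow K-1-\alpha=1 .$$
The difference $(K-Z/\lambda)^+-(K-Z)^+$ lies between $(1-1/\lambda)Z\,\mathbf 1[Z<K]$ and $(1-1/\lambda)Z\,\mathbf 1[Z<\lambda K]$. Hence $(1/\theta-1)/(1-1/\lambda)\to\alpha$, which implies $\alpha_m\to\alpha$. The sum of the right sides of (4) and (5) thus tends to
$$\frac{\rho\alpha}{1+\alpha}+\frac{\rho}{1+\alpha}=\rho .$$
Fix $m$ so that this sum is at most $\rho+\delta/2$.

*Finite horizon.* Run all horizons on the same symbols and coins. Almost surely, $\tau$ and $q$ equal their infinite-horizon values for all large $L$. Both $\psi(q)$ and $P_\tau$ lie in $[0,1]$, so bounded convergence completes the proof. ∎

### 2.4 Synchronization

For $z\in\mathbb Z_Q^T$, let $M^*(z)=\max_{0\le t\le T}M_t(z)$, and let $\sigma(z)$ be the first time at which this maximum is attained. Put
$$G_t(z)=\max_{t\le i\le T}\frac{M_i(z)}{M_t(z)},\qquad w_t=\mathbb E[M_t;\ \sigma=t].$$
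Note that $G_t(z)\ge1$, that $G_t(z)$ depends only on $z_{>t}$, and that $\sum_{t=0}^Tw_t=\mathbb EM^*$.

The next proposition is all that the rest of the paper uses from this section.

**Proposition 6.** For every $\delta>0$, there are integers $m,T\ge1$, reals $\Lambda,w>0$ with $w_t\ge w$ for all $t$, a finitely supported random variable $s$, and measurable functions
$$\tau(s,z,y)\in\{0,\dots,T\},\qquad\kappa(s,z,y)\ge0,\qquad q(s,z,y)\in[0,1]$$
with the following properties. Here $z\in\mathbb Z_Q^T$ and $y\in[0,1)^T$ are uniform, and $s,z,y$ are independent.

**(a)** Fix $(s,z,y)$ with $\tau(s,z,y)=t$, and fix any $\tilde z$ with $\tilde z_{\le t}=z_{\le t}$. Obtain $\tilde y$ from $y$ by resampling the coordinates after $t$. Then
$$\mathbb E\,q(s,\tilde z,\tilde y)\le\kappa(s,z,y)\,G_t(\tilde z).$$

**(b)** $\mathbb E[\kappa;\ \tau=t]\le\Lambda w_t$ for every $t$.

**(c)** $\mathbb E\psi(q)+\Lambda\,\mathbb EM^*\le\rho+2\delta$.

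*Proof.* Take $m$ and $L$ from Lemma 5, and let $T\ge L$. Let the *delay* $s$ be uniform in $\{0,\dots,T-L\}$. Start a buyer at time $s$, using the symbols and coins with indices $s+1,\dots,s+L$. Let $\tau$ be the absolute time of its last offer, $\kappa$ its price at that offer, and $q$ its multiplier.

In the setting of (a), the buyer run on $(s,\tilde z,\tilde y)$ also makes an offer at time $t$, at price $\kappa(s,z,y)$. So (a) follows from Lemma 4.

Splitting the walk at time $t$ gives $w_t=A_tB_{T-t}$, where
$$A_t=\mathbb E[M_t;\ M_t>M_i\text{ for all }i<t],\qquad B_t=\Pr[M_i\le1\text{ for all }i\le t].$$
By (2), $B_t$ decreases to $B_\infty=1-1/\lambda>0$. Weighting paths by $M_t$ makes the steps independent with up-probability $(m+1)/Q>1/2$. Reversing their order shows that $A_t$ is the probability that this upward-biased walk is strictly above its starting point at times $1,\dots,t$. So $A_t$ also decreases to a positive limit $A_\infty$.

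Put $w=A_\infty B_\infty$. Then $w_t\ge w$ for all $t$, and $\mathbb EM^*/(T+1)\to w$ as $T\to\infty$.

Since the delay is uniform, $\mathbb E[\kappa;\tau=t]\le\mathbb E\kappa/(T-L+1)$. Hence (b) holds with
$$\Lambda=\frac{\mathbb E\kappa}{(T-L+1)\,w}.$$
The law of $(\kappa,q)$ does not depend on $T$, and $\Lambda\,\mathbb EM^*\to\mathbb E\kappa$ as $T\to\infty$. So Lemma 5 gives (c) for large $T$. ∎

## 3. A deletion map

We now construct two sets of strings, with a labeling of the strings for each of exponentially many *keys*. Given a key, one can move from a longer string to a shorter string with any desired label. Under each other key, the same move almost always preserves the label.

**Lemma 7.** Fix $Q$ and $\eta\in(0,1/2]$. There is $c_1>0$ such that, for all large $\Delta$ and all $N\le2^{c_1\Delta}$, there are functions $g_1,\dots,g_N:[\Delta]\to\mathbb Z_Q$ with the following properties.

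1. For all $j$ and $a$, the density $d_j(a)=|g_j^{-1}(a)|/\Delta$ is at least $\eta/(2Q)$.
2. For all $j\ne j'$ and all $a$, the function $g_{j'}$ is nonzero on at most a $2\eta$ fraction of $g_j^{-1}(a)$.

*Proof.* Choose all values independently. Give each nonzero symbol probability $\eta/Q$, and give zero the remaining probability.

By Hoeffding's inequality, property 1 fails for a given $(j,a)$ with probability at most $e^{-\eta^2\Delta/(2Q^2)}$. Given a function $g_j$ with property 1, property 2 fails for a given $(j',a)$ with probability at most $e^{-\eta^3\Delta/Q}$. A union bound completes the proof. ∎

For an integer $D\ge2$, let
$$X=\mathbb Z_Q\times[\Delta]^{D-1},\qquad Y=\mathbb Z_Q\times[\Delta]^{D}.$$
The *label* of a string $u=(u_0;u_1,u_2,\dots)$ in $X$ or $Y$ under the key $j\in[N]$ is
$$\ell_j(u)=u_0+\sum_{l\ge1}g_j(u_l)\in\mathbb Z_Q .$$
For a uniform string, the label is uniform and independent of $(u_l)_{l\ge1}$.

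For $u\in Y$ and a target label $a'$, define a random outcome $\mathrm{Del}_j(u,a')$ as follows. Let
$$I=\{l\in[D]:\ g_j(u_l)=\ell_j(u)-a'\},\qquad d=d_j(\ell_j(u)-a').$$
Select at most one index, each $l\in I$ being selected with probability $1/\max(|I|,Dd)$. If an index is selected, delete that entry and return the resulting string, which lies in $X$ and has label $a'$ under $j$. Otherwise, *fail*.

For the reverse direction, let $x\in X$ and $a\in\mathbb Z_Q$. Choose a uniform member of $g_j^{-1}(a-\ell_j(x))$, and insert it into $x$ at a uniform one of the $D$ possible positions. Let $\mu_{j,x,a}$ be the resulting distribution on $Y$.

**Lemma 8.** Let $U$ be uniform in $Y$.

1. For any target $a'$, and conditioned on any value of $\ell_j(U)$, the map $\mathrm{Del}_j(U,a')$ fails with probability at most $\sqrt{2Q/(\eta D)}$.
2. For all $x\in X$ and $u\in Y$,
$$\Pr\big[U=u,\ \mathrm{Del}_j(U,\ell_j(x))=x\big]\le\frac1{|X|}\sum_{a\in\mathbb Z_Q}\mu_{j,x,a}(u).$$
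3. A string $u\sim\mu_{j,x,a}$ always has $\ell_j(u)=a$. For each $j'\ne j$, it has $\ell_{j'}(u)=\ell_{j'}(x)$ with probability at least $1-2\eta$.

*Proof.* For part 1, conditioned on the label, $|I|$ is binomial with parameters $D$ and $d$. By Cauchy–Schwarz, the failure probability is
$$\mathbb E\big(1-|I|/(Dd)\big)^+\le(Dd)^{-1/2}.$$
Now apply Lemma 7(1).

For part 2, suppose that exactly $i$ of the $D$ possible deletions turn $u$ into $x$. Let $d=d_j(\ell_j(u)-\ell_j(x))$. The left side is at most
$$\frac{i}{|Y|\,Dd}=\frac1{|X|}\cdot\frac{i}{D\cdot\Delta d}=\frac{\mu_{j,x,\ell_j(u)}(u)}{|X|}.$$

For part 3, inserting an entry $b$ adds $g_j(b)$ to the label under $j$ and adds $g_{j'}(b)$ to the label under $j'$. Now apply Lemma 7(2). ∎

## 4. The hard instance

### Parameters

Put $\delta=\varepsilon/10$ and apply Proposition 6. By part (c), we can choose an integer $R\ge2$ and $\eta\in(0,1/2]$ so that
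$$\mathbb E\psi(q)+\frac R{R-1}\,\Lambda'\,\mathbb EM^*\le\rho+3\delta,\qquad\text{where }\Lambda'=\Lambda+\frac{2\eta T}{w}. \tag{6}$$
Choose $D\ge2$ with $T\sqrt{2Q/(\eta D)}\le\delta$, and put $H=(T+1)R$. All these constants depend only on $\varepsilon$.

Given $k$ and $S$, let $N=\lceil H^2S/\delta\rceil$. Let $\Delta$ be the largest integer such that
$$k':=R\,|X|^T=R\,(Q\Delta^{D-1})^T\le k .$$
Then $\Delta=\Theta(k^{1/((D-1)T)})$. Set $c=1/(DT)$. If $k$ is large and $S\le2^{k^c}$, then $N\le2^{c_1\Delta}$, so Lemma 7 applies.

We build an instance with $k'$ parts and pad it to $k$ parts in Section 6.

### The tree and the elements

Consider the complete $N$-ary tree of depth $H$. Its leaves are the sequences $v\in[N]^H$. The leaf $v$ uses the key $v_{iR}$ for step $i$ of the walk. Thus it assigns to each $x=(x_1,\dots,x_T)$ in $X^T$ or $Y^T$ the sequence
$$z^v(x)=\big(\ell_{v_{iR}}(x_i)\big)_{i=1}^T\in\mathbb Z_Q^T .$$
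If $x$ is uniform, then so is $z^v(x)$.

The **parts** are the pairs $(r,x)\in\{0,\dots,R-1\}\times X^T$. Part $(r,x)$ contains one element $e=(v,r,x)$ for each leaf $v$. The **phase** of this element is
$$\varphi(e)=R\,\sigma(z^v(x))+r\in\{0,\dots,H-1\}.$$

### The objective

The features form a probability space. A random feature $\omega$ has a *core*, which consists of the following independent data:

- a delay $s$, distributed as in Proposition 6;
- a uniform position $u\in Y^T$;
- a uniform coin in $[0,1)$ at every node of the tree.

For a leaf $v$, let $y^v_i$ be the coin at the ancestor of $v$ at depth $iR$.

For each leaf $v$, the feature also carries fresh randomness, independent of the core and of the other leaves. It uses this randomness to run the following procedure.

1. Compute $t=\tau(s,z^v(u),y^v)$.
2. Draw $r$ uniformly from $\{0,\dots,R-1\}$.
3. Draw $z'\in\mathbb Z_Q^T$ with probability $\chi_t(z')=Q^{-T}M_t(z')\,\mathbf 1[\sigma(z')=t]/w_t$.
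4. Independently for each $i\in[T]$, draw $x_i=\mathrm{Del}_{v_{iR}}(u_i,z'_i)$.
5. If no deletion fails, declare that the element $(v,r,x)$ covers $\omega$.

Let $F_e$ be the set of features covered by $e$, and define
$$f(A)=\Pr\Big[\omega\in\bigcup_{e\in A}F_e\Big].$$
This is a fixed coverage function with values in $[0,1]$.

### The stream

Choose a uniform *hidden leaf* $h$. For $\varphi=0,\dots,H-1$ in turn, present all elements $e=(v,r,x)$ with $\varphi(e)=\varphi$ and $v_{\le\varphi}=h_{\le\varphi}$, in a fixed order.

The stream up to the end of phase $\varphi$ depends only on $h_{\le\varphi}$. Every leaf has the same number of elements in a given phase, so the phase lengths do not depend on $h$.

## 5. The large gap

Fix the hidden leaf $h$ throughout this section.

**Lemma 9.** The set $O=\{(h,r,x):\ (r,x)\text{ is a part}\}$ is independent, is contained in the stream, and satisfies $f(O)\ge1-\delta$.

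*Proof.* The first two claims are immediate. The set $O$ covers $\omega$ unless a deletion fails in the procedure for $h$. The target $z'$ depends on $u$ only through $z^h(u)$. Condition on both $z^h(u)$ and $z'$, and apply Lemma 8(1) to each of the $T$ deletions. The total failure probability is at most $\delta$, by the choice of $D$. ∎

Call an element $e=(v,r,x)$ a **decoy** if $v_i=h_i$ for all $i\le\varphi(e)$ and $v_i\ne h_i$ for all $i>\varphi(e)$.

Give each feature the multiplier $q_h(\omega)=q(s,z^h(u),y^h)$. It depends only on the core, and it has the same law as $q$ in Proposition 6.

**Lemma 10.** Every element $e$ satisfies $f(\{e\})\le W/k'$, where $W=\lambda^T/w$. Every decoy $e=(v,r,x)$ satisfies
$$\mathbb E\big[q_h\mathbf 1_{F_e}\big]\le\frac{\Lambda'}{k'}\,M^*(z^h(x)).$$

*Proof.* Fix $e=(v,r,x)$. Put $z'=z^v(x)$, $z^*=z^h(x)$ and $t=\sigma(z')$. The element $e$ covers $\omega$ exactly when the procedure for $v$ computes this $t$, draws this $r$ and this $z'$, and returns $x$.

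For $z\in\mathbb Z_Q^T$, let $\mu_z$ be the product over $i$ of the distributions $\mu_{v_{iR},x_i,z_i}$. Every $u$ in its support has $z^v(u)=z$. Apply Lemma 8(2) in each of the $T$ coordinates, and recall that $k'=R|X|^T$. For any nonnegative function $\Phi$ of the core, we obtain
$$\mathbb E[\Phi\,\mathbf 1_{F_e}]\le\frac{M_t(z')}{k'w_t}\cdot Q^{-T}\sum_{z\in\mathbb Z_Q^T}\ \mathbb E_{u\sim\mu_z}\ \mathbb E_{s,\text{coins}}\big[\Phi;\ \tau(s,z,y^v)=t\big]. \tag{7}$$
Taking $\Phi=1$ proves the first claim.

Now let $e$ be a decoy, and take $\Phi=q_h$. Since $tR\le\varphi(e)<(t+1)R$, the leaves $v$ and $h$ have the same key and the same depth-$iR$ ancestor for every step $i\le t$. For every step $i>t$, they have different keys and different ancestors. This has three consequences.

- We have $z'_{\le t}=z^*_{\le t}$, so $M_t(z')=M_t(z^*)$.
- The coin sequence $y^h$ is $y^v$ with the coordinates after $t$ resampled.
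- By Lemma 8(3), a position $u\sim\mu_z$ always has $z^h(u)_{\le t}=z_{\le t}$. With probability at least $1-2\eta T$, it also has $z^h(u)_{>t}=z^*_{>t}$.

When this last event holds, apply Proposition 6(a) with $\tilde z=z^h(u)$, noting that $G_t(\tilde z)=G_t(z^*)$. When it fails, use $q_h\le1$. The term for $z$ in (7) is then at most
$$G_t(z^*)\ \mathbb E_{s,y}\big[\kappa(s,z,y);\ \tau(s,z,y)=t\big]+2\eta T .$$
Average over $z$, and use Proposition 6(b) together with $G_t\ge1$ and $w_t\ge w$:
$$\mathbb E[q_h\mathbf 1_{F_e}]\le\frac{M_t(z^*)}{k'w_t}\Big(\Lambda w_t\,G_t(z^*)+2\eta T\Big)\le\frac{\Lambda'}{k'}\,M_t(z^*)\,G_t(z^*)\le\frac{\Lambda'}{k'}\,M^*(z^*).\qquad∎$$

**Lemma 11.** Every independent set $A$ of decoys satisfies $f(A)\le\rho+3\delta$.

*Proof.* Condition on the core of the feature. For a leaf $v$, let $\zeta_v$ be the conditional probability that some element of $A$ with leaf $v$ covers the feature. For distinct leaves these events are conditionally independent.

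All decoys with leaf $v$ have the same phase, namely the length of the common prefix of $v$ and $h$. They therefore have the same value of $r$. By step 2 of the procedure, $\zeta_v\le1/R$.

For $0\le\zeta\le1/R$ we have $1-\zeta\ge\exp(-\frac R{R-1}\zeta)$. Together with (1), this bounds the conditional probability of being covered:
$$1-\prod_v(1-\zeta_v)\le1-\exp\Big(-\frac R{R-1}\sum_v\zeta_v\Big)\le\psi(q_h)+\frac R{R-1}\,q_h\sum_v\zeta_v .$$
Taking expectations gives
$$f(A)\le\mathbb E\psi(q)+\frac R{R-1}\sum_{e\in A}\mathbb E[q_h\mathbf 1_{F_e}].$$
The set $A$ has at most one element in each part. So by Lemma 10, the last sum is at most
$$\frac{\Lambda'}{k'}\sum_{(r,x)}M^*(z^h(x))=\Lambda'\,\mathbb EM^* .$$
The lemma now follows from (6). ∎

## 6. Indistinguishability and the proof of Theorem 1

In the bit model, an algorithm could learn most of $h$ from later arrivals and then name elements that it never stored. We prevent this in a standard way, with random tags.

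Put $\varepsilon'=\delta^2/W$ and $B=\lceil2/\varepsilon'\rceil$. Replace each element $e$ by $2^B$ copies $(e,\xi)$, one for each $\xi\in\{0,1\}^B$. All copies lie in the same part as $e$ and cover $F_e$. Draw independent uniform tags $\xi_e$, and present $(e,\xi_e)$ wherever the stream presented $e$. Lemmas 9–11 are unaffected.

**Lemma 12.** In either model, an algorithm with memory $S$ obtains value at most $\rho+4\delta$ with probability at least $1-2\delta$.

*Proof.* By fixing the random bits, we may assume that the algorithm is deterministic. For each phase $\varphi$, we define a set $\mathcal R_\varphi$ of *remembered* elements among those presented in that phase. It will be independent of $h_{>\varphi}$ and satisfy $\mathbb E|\mathcal R_\varphi|\le S$.

*Element model.* Let $\mathcal R_\varphi$ be the set of phase-$\varphi$ elements that are in the buffer at the end of phase $\varphi$. Both properties are clear. Moreover, every output element is remembered.

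*Bit model.* Let $\mathcal I_\varphi$ consist of $h_{\le\varphi}$, the tags of the earlier phases, and the state at the end of phase $\varphi$. Put a presented element $e$ of this phase in $\mathcal R_\varphi$ if some value of $\xi_e$ has conditional probability greater than $\varepsilon'$ given $\mathcal I_\varphi$. This set is determined by $\mathcal I_\varphi$, so it is independent of $h_{>\varphi}$.

Given $h_{\le\varphi}$ and the earlier tags, the tags of phase $\varphi$ are independent and uniform. The state carries at most $S$ bits of information about them. By subadditivity of entropy, the expected sum of their individual entropy losses is at most $S$. The tag of a remembered element has conditional entropy at most $1+(1-\varepsilon')B\le B-1$, so it loses at least one bit. All the losses are nonnegative. Hence $\mathbb E|\mathcal R_\varphi|\le S$.

We also need to bound the value of unremembered elements in this model. The output is determined by $\mathcal I_\varphi$, $h_{>\varphi}$ and the tags of later phases. The last two are jointly independent of $\mathcal I_\varphi$ and the tags of phase $\varphi$. So, conditioned on all three, each unremembered phase-$\varphi$ element in the output carries the correct tag with probability at most $\varepsilon'$.

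The output has at most $k'$ elements. Summing over phases, the expected number of unremembered output elements that occurred in the stream is at most $\varepsilon'k'$. By Lemma 10, their expected total value is at most $\varepsilon'W=\delta^2$. By Markov's inequality, it exceeds $\delta$ with probability at most $\delta$.

*Both models.* A remembered element $(v,r,x)$ of phase $\varphi$ is a decoy unless $v_i=h_i$ for some $i>\varphi$. Since $h_{>\varphi}$ is uniform and independent of $\mathcal R_\varphi$, this has conditional probability at most $H/N$. So the probability that some remembered element is not a decoy is at most $H^2S/N\le\delta$.

Thus, with probability at least $1-2\delta$, the remembered output elements form an independent set of decoys, and the other output elements add at most $\delta$. Lemma 11 completes the proof. ∎

**Proof of Theorem 1.** Add $k-k'$ parts, each with a single element that covers nothing, and present these elements last. Lemma 12 is unaffected. Every input now has rank $k$, all inputs have the same length, and
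$$|V|\le k\,2^BN^H=O_\varepsilon(kS^H).$$

It remains to make the objective unweighted. There are at most $(|V|+1)^k$ independent sets. By Hoeffding's inequality and a union bound, there is a sample of $O(\delta^{-2}k\log|V|)$ features with the following property: for every independent $A\subseteq V$, the fraction $\hat f(A)$ of the sample covered by $A$ is within $\delta$ of $f(A)$. Fix such a sample, and use $\hat f$ as the objective.

By Lemma 9, every input has $\mathrm{OPT}\ge1-2\delta$. By Lemma 12, with probability at least $1-2\delta\ge1-\varepsilon$, the algorithm obtains at most $\rho+5\delta$. Since $\delta=\varepsilon/10$,
$$\rho+5\delta\le(\rho+\varepsilon)(1-2\delta)\le(\rho+\varepsilon)\,\mathrm{OPT}.\qquad∎$$

**Remark.** The exponent $c$ given by this proof tends to $0$ as $\varepsilon\to0$. The proof does not decide whether ratios strictly between $\rho$ and $1/2$ require memory $2^{\Omega(k)}$.
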